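\documentclass{amsart}
\usepackage{amssymb,mathtools}

\renewcommand{\phi}{\varphi}
\newcommand{\Fut}{\mathrm{Fut}}
\newcommand{\PSH}{\mathrm{PSH}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\gr}{\mathrm{gr}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title{Twisted K\"ahler-Einstein metrics and K-polystability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that a twisted K\"ahler-Einstein metric exists if and only if a twisted K-polystability condition holds. The twisting can be any positive klt current, and automorphisms are allowed. In general the stability condition has to involve degenerations with irrational weights, as an example on the projective plane shows.
\end{abstract}
\maketitle

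\section{Introduction}
Let $M$ be a compact K\"ahler manifold of dimension $n$, and let $\beta$ be a closed positive $(1,1)$-current on $M$. We assume throughout that $\beta$ is klt, i.e.\ that $e^{-\psi}$ is locally integrable for the local potentials $\psi$ of $\beta$, and we set $\alpha=c_1(M)-[\beta]$.

We ask when $\alpha$ contains a twisted K\"ahler-Einstein metric, that is, a solution of
\begin{equation}\label{eq:tke}
\mathrm{Ric}(\omega)=\omega+\beta .
\end{equation}
This is understood as the Monge-Amp\`ere equation \eqref{eq:MA} below. If $\alpha$ is a K\"ahler class, then solutions have bounded potentials, and they are smooth wherever $\beta$ is smooth \cite{BBEGZ}. Our main result answers the question in this case.

\begin{thm}\label{thm:main}
Suppose that $\alpha$ is a K\"ahler class. Then $(M,\beta)$ admits a twisted K\"ahler-Einstein metric if and only if it is K-polystable.
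\end{thm}

K-polystability is defined in Section~\ref{sec:K}, using special degenerations whose weights are real numbers. The degenerations induced by $\mathbf{C}^*$-actions will be called rational. They suffice for the usual twisting terms, but not in general.

\begin{thm}\label{thm:rational}
\leavevmode
\begin{itemize}
\item[(a)] Suppose that $\alpha$ is K\"ahler, and that $\beta$ has zero Lelong numbers (for instance $\beta$ is smooth) or has analytic singularities. Then K-polystability can be tested on rational special degenerations.
\item[(b)] There is a klt current $\beta\in c_1(\mathcal{O}(1))$ on $\mathbf{P}^2$ that admits no twisted K\"ahler-Einstein metric, although every non-trivial rational special degeneration has positive twisted Futaki invariant, and every non-trivial normal ample test configuration has positive twisted Ding invariant.
\end{itemize}
\end{thm}

Ross-Sz\'ekelyhidi~\cite{RS} proved existence when $M$ is Fano, $\beta$ is a smooth form that is an average of the divisors in a linear system, and $(M,\beta)$ is K-stable. Theorems~\ref{thm:main} and~\ref{thm:rational}(a) contain this result. They remove the conditions on $\beta$ and its class, allow automorphisms, and give the converse. For $\beta=0$, existence is the theorem of Chen-Donaldson-Sun~\cite{CDS}, and the converse is due to Berman~\cite{Berman}. When $\beta$ is a $\mathbf{Q}$-divisor, existence was proved by Liu-Xu-Zhuang~\cite{LXZ}, building on Li~\cite{Li}. The algebraic theory for semiample twists has been developed by Blum-Liu-Zhou~\cite{BLZ} and Hattori~\cite{Hat}.

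For general currents the earlier existence theorems assume a uniform stability condition. This is so in Berman-Boucksom-Jonsson~\cite{BBJ}, in Han-Li~\cite{HL}, who allow automorphisms, and in Zhang~\cite{Zh} and Darvas-Zhang~\cite{DZ,DZ2}, who assume that the threshold $\delta$ in \eqref{eq:delta} is greater than 1. Li-Sun-Wang-Zhou~\cite{LSWZ} recently showed that $\delta>1$ is equivalent to the existence of a unique solution. The new content of our results is in the borderline case $\delta=1$. Theorem~\ref{thm:rational}(b) shows that the word ``uniformly'' cannot be deleted from the existence part of \cite[Theorem A]{BBJ}. For a related role of irrational degenerations in the constant scalar curvature problem, see Tian-Zhang~\cite{TZ}.

The analytic part of our argument only needs $\alpha$ to be big. It gives the following criterion, which also addresses the problem, raised in \cite{DZ}, of allowing automorphisms in big classes.

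\begin{thm}\label{thm:big}
Suppose that $\alpha$ is big. Then $(M,\beta)$ admits a twisted K\"ahler-Einstein metric if and only if $\Fut_\beta(v)\geq0$ for all quasi-monomial valuations $v$, with equality only for product valuations.
\end{thm}

\begin{cor}\label{cor:lelong}
For $\alpha$ big, the solvability of \eqref{eq:tke} depends only on $[\beta]$ and on the generic Lelong numbers of $\beta$ along divisors over $M$. In particular, for smooth $\beta\geq0$ it depends only on $[\beta]$.
\end{cor}

Unlike \cite{LXZ,DZ2}, we do not treat singular $M$.

In Section~\ref{sec:K} we define K-polystability and show that valuations computing $\delta\leq 1$ induce special degenerations. For this we run the construction of complements from \cite{LXZ} with error terms, and then apply their finite generation theorem. Section~\ref{sec:proof} contains the analytic argument. If there is no solution, we build a ray along which the Ding functional is bounded above, as in \cite{DZ}, after normalizing by automorphisms as in \cite{DR,Li}. The main point is that this ray is the ray of a single quasi-monomial valuation, and that this valuation stays a definite distance away from the product valuations. The converse uses the equality case of Berndtsson's convexity theorem \cite{Bern}, in the generality proved in \cite{LSWZ}. The example is in Section~\ref{sec:example}.

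\section{K-stability}\label{sec:K}
From now on $\alpha$ is big, and $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\overline\partial$. Since $-K_M$ is big, $M$ is projective, and $\mathrm{Aut}^0(M)$ is a linear algebraic group acting faithfully on some $H^0(M,-mK_M)$.

Fix a smooth form $\theta\in\alpha$. We write $\theta_u=\theta+dd^cu$, and let $V_\theta$ be the largest non-positive function in $\PSH(\theta)$. Products of currents are non-pluripolar products. Choose a smooth volume form $\Omega$ and a quasi-psh function $\psi$ with $\mathrm{Ric}(\Omega)+dd^c\psi=\theta+\beta$, and put $\mu=e^{-\psi}\Omega$. A solution of \eqref{eq:tke} is a current $\theta_u$, where $u\in\PSH(\theta)$ satisfies
\begin{equation}\label{eq:MA}
\theta_u^n=e^{-u}\mu,\qquad u-V_\theta\in L^\infty .
\end{equation}

\subsection{Valuations}
By a valuation we mean a non-trivial quasi-monomial valuation \cite{JM}. Such a valuation $v=v_a$ is given by a birational morphism $\pi:Y\to M$ from a projective manifold, algebraic coordinates $y_1,\ldots,y_n$ at a point of $Y$, and weights $a_1,\ldots,a_r>0$. We put $a_i=0$ for $i>r$. Then $v(f)$ is the least weight of a monomial in the Taylor series of $f\circ\pi$.

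We can arrange that the Jacobian of $\pi$ is a unit times $\prod_{i\leq r}y_i^{k_i}$, and then the log discrepancy is $A(v)=\sum a_i(k_i+1)$. When convenient we can also arrange that $a_1,\ldots,a_r$ are linearly independent over $\mathbf{Q}$. If they are commensurable, then $v$ is divisorial.

After scaling the coordinates, let $P_t\subset M$ be the image of the polydisc $\{|y_i|^2<e^{-ta_i}\}$, for $t\geq0$. The Kiselman number of a quasi-psh function $\phi$ is
\[ v(\phi)=-\lim_{t\to\infty}t^{-1}\sup_{P_t}\phi . \]
We recall its properties from \cite{BFJ,JM2}. It depends only on $v$, it is additive in $\phi$, and $v(\log|f|^2)=v(f)$. By convexity in $t$ there is a constant $C$, independent of $\phi$ and $t$, such that
\begin{equation}\label{eq:kis}
\sup_{P_t}\phi\leq C-tv(\phi)\qquad\text{for } \phi\in\PSH(\theta),\ \phi\leq0 .
\end{equation}
The same holds with any other smooth form in place of $\theta$. The multiplier ideals of $\phi$ satisfy
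\begin{equation}\label{eq:dem}
v(\mathcal{J}(m\phi))\leq m\,v(\phi)\leq v(\mathcal{J}(m\phi))+A(v).
\end{equation}
We write $v\leq v'$ if $v(\phi)\leq v'(\phi)$ for all $\phi$. Increasing the weights increases $v_a$, so by homogeneity $v_a(\phi)$ is continuous in $a$. We set $v(\beta)=v(\psi)$ and $A_\beta(v)=A(v)-v(\beta)$.

The next lemma is a consequence of a theorem of Xu~\cite{Xu}. The reduction to graded sequences of ideals is due to Jonsson-Musta\c{t}\u{a}~\cite{JM,JM2}.

\begin{lem}\label{lem:lct}
For a quasi-psh function $\rho$ let $\lambda(\rho)=\sup_v v(\rho)/A(v)$. Then $\lambda(\rho)$ is finite, and $e^{-\rho}$ is integrable if and only if $\lambda(\rho)<1$. If $\lambda(\rho)>0$, then the supremum is attained.
\end{lem}
\begin{proof}
The first two statements are the valuative criterion of integrability \cite{BFJ}, \cite[Theorem B.5]{BBJ}. For the last, consider all real valuations $w$ with $A(w)\leq1$, not necessarily quasi-monomial, with the topology of pointwise convergence on ideals. This space is compact, since $A$ is lower semicontinuous and $w(\mathfrak{b})\leq A(w)/\mathrm{lct}(\mathfrak{b})$ for non-zero ideals $\mathfrak b$. The continuous functions $m^{-1}w(\mathcal{J}(m\rho))$ converge uniformly on it. For quasi-monomial $w$ this follows from \eqref{eq:dem}, and the general case follows by retraction to log resolutions \cite{JM}. The limit attains its maximum, which is at least $\lambda(\rho)$, at some $w$.

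The graded sequence of ideals $\mathfrak{a}_k=\{f: w(f)\geq k\}$ has log canonical threshold at most $A(w)\leq1$. By \cite[Theorem 1.1]{Xu} this threshold is computed by a quasi-monomial valuation $v$. Scale $v$ so that $\inf_k v(\mathfrak{a}_k)/k=1$. Then $A(v)\leq1$. For any ideal $\mathfrak{b}$ we have $\mathfrak{b}^k\subset\mathfrak{a}_{\lfloor kw(\mathfrak{b})\rfloor}$, so $v(\mathfrak{b})\geq w(\mathfrak{b})$. It follows that $v(\rho)\geq\lambda(\rho)$.
\end{proof}

In particular $A_\beta\geq cA$ for some $c>0$, because $\beta$ is klt.

\subsection{The twisted Futaki invariant}
Given a valuation $v$ and $\tau\in\mathbf{R}$, let
\[ \phi^v_\tau=\sup\{\phi\in\PSH(\theta)\,:\,\phi\leq0,\ v(\phi)\geq\tau\}. \]
By \eqref{eq:kis} this is either identically $-\infty$, or it is $\theta$-psh with $v(\phi^v_\tau)\geq\tau$. It is concave in $\tau$ and equals $V_\theta$ for $\tau\leq v(V_\theta)$. By Skoda's theorem it is $-\infty$ for $\tau>CA(v)$. We define
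\[ S(v)=S_\alpha(v)=\frac{1}{\vol(\alpha)}\int_0^\infty\Big(\int_M\theta_{\phi^v_\tau}^n\Big)\,d\tau . \]
By the monotonicity of masses \cite{WN}, the inner integral is the largest mass of a positive current in $\alpha$ whose Kiselman number is at least $\tau$.

\begin{lem}\label{lem:S}
\leavevmode
\begin{itemize}
\item[(a)] We have $v(V_\theta)<S(v)\leq CA(v)$.
\item[(b)] If $\alpha$ is K\"ahler, then $S_{\alpha'}(v)/S_\alpha(v)\to1$ as $\alpha'\to\alpha$, uniformly in $v$.
\item[(c)] If $\alpha=c_1(L)$ with $L$ ample, then $S(v)$ is the expected vanishing order $S_L(v)$ of Blum-Jonsson \cite{BJ}.
\end{itemize}
\end{lem}
\begin{proof}
The upper bound in (a) is clear. For the lower bound, let $\theta_\phi$ be a K\"ahler current, and let $s$ be a section of an ample line bundle with $v(s)>0$. For small $\epsilon>0$ the function $\phi+\epsilon\log|s|^2$ has positive mass, and its Kiselman number is greater than $v(V_\theta)$.

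Part (b) holds because $\vol(\alpha)S_\alpha(v)$ is homogeneous in $\alpha$, and increases when a K\"ahler class is added to $\alpha$.

For (c), recall that $S_L(v)$ is defined by the same formula, with the inner integral replaced by the volume $\vol(\tau)$ of the graded linear series $\{s\in H^0(mL): v(s)\geq m\tau\}$. A basis $s_i$ of the $m$-th piece gives a potential $m^{-1}\log\sum|s_i|^2$ with Kiselman number at least $\tau$. By Fujita approximation \cite{LM} its mass tends to $\vol(\tau)$, for all $\tau$ except possibly the maximal vanishing order. Conversely, by \cite[Theorem 1.4]{DX} the mass of $\phi^v_\tau$ is at most $\lim n!\,m^{-n}h^0(mL\otimes\mathcal{J}(m\phi^v_\tau))$. By \eqref{eq:dem} this is at most $\vol(\tau')$ for each $\tau'<\tau$.
\end{proof}

\begin{defn}
The twisted Futaki invariant of $v$ is $\Fut_\beta(v)=A_\beta(v)-S(v)$. The stability threshold is
\begin{equation}\label{eq:delta}
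\delta=\inf_v A_\beta(v)/S(v)>0 .
\end{equation}
\end{defn}

Let $\xi\neq 0$ be a real holomorphic vector field such that the flow of $J\xi$ lies in a compact torus of $\mathrm{Aut}^0(M)$. Denote its complex flow by $\sigma_z$. As $t\to+\infty$, the general point flows under $\sigma_t$ to one component of the fixed locus. At a point $p$ of this component there are algebraic coordinates in which $\sigma_z(y)_i=e^{-a_iz/2}y_i$, with $a_i\geq0$. These weights define a valuation $v_\xi$, whose polydiscs are $P_t=\sigma_t(P_0)$.

\begin{defn}
A product valuation is a valuation of the form $v_\xi$, where $\sigma_z^*\beta=\beta$ for all $z\in\mathbf{C}$.
\end{defn}

For the rest of this section $\alpha$ is K\"ahler. Nadel's vanishing theorem gives $H^i(M,\mathcal{O})=0$ for $i>0$. So we can fix ample line bundles $L_1,\ldots,L_k$ such that $\alpha$ is a positive combination of their classes, and we take $k=1$ if $\alpha$ is rational. Let
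\[ R=\bigoplus_{m\in\mathbf{N}^k}H^0(M,m_1L_1+\cdots+m_kL_k), \]
graded by total degree. A valuation $v$ filters each summand, and we write $\gr_vR$ for the associated graded ring.

\begin{defn}
A special degeneration is a valuation $v$ such that $\gr_vR$ is finitely generated and $\mathrm{Proj}\,\gr_vR$ is normal. It is rational if $v$ is divisorial. The pair $(M,\beta)$ is K-polystable if $\Fut_\beta(v)\geq0$ for all special degenerations $v$, with equality only if $v$ is a product valuation.
\end{defn}

By Theorem~\ref{thm:main}, this notion does not depend on the choice of the $L_i$. Let us compare it with the definition in \cite{RS}, where $k=1$. Embed $M$ in $\mathbf{P}^N$ by a basis $s_i$ of sections of a suitable power of $L_1$, compatible with $v$. The diagonal one-parameter group with weights $v(s_i)$ degenerates $M$ to $\mathrm{Proj}\,\gr_vR$. If $v$ is divisorial, then after scaling this group is a $\mathbf{C}^*$-action $\lambda$, and we have a special degeneration in the sense of \cite{RS}.

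If $\beta$ is as in \cite{RS}, then by \cite[Proposition 7]{RS} the twisted Futaki invariant of $\lambda$ is the log Futaki invariant for a general member $D$ of the linear system. Up to a positive factor this equals $A(v)-v(D)-S(v)$, see \cite{BHJ,Fuj}. For general $D$ we have $v(D)=v(\beta)$, so the two invariants agree up to this factor.

\subsection{Finite generation}
A complement of a pair $(X,\Delta)$ is an effective $\mathbf{Q}$-divisor $\Gamma\sim_{\mathbf{Q}}-K_X-\Delta$ such that $(X,\Delta+\Gamma)$ is log canonical. We say that $v$ is an lc place of $\Gamma$ if its log discrepancy for this pair is zero. We use three results of Liu-Xu-Zhuang.
\begin{itemize}
\item[(L1)] \cite[Theorem 1.2]{LXZ} If $(X,\Delta)$ is a log Fano pair with $\delta(X,\Delta)\leq1$, then this threshold is attained by a divisorial valuation.
\item[(L2)] \cite[Lemma 3.2]{LXZ} Let $X$ be $\mathbf{Q}$-factorial of Fano type, $D$ an effective $\mathbf{Q}$-divisor, and $F$ a reduced divisor. There is an $\epsilon_0\in(0,1)$, depending only on $\dim X$ and the coefficients of $D$, such that if $(X,D+(1-\epsilon_0)F)$ has a complement, then so does $(X,D+F)$.
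\item[(L3)] \cite[Theorem 4.2]{LXZ} Let $(X,\Delta)$ be log Fano, $\pi:Y\to X$ a log resolution, and $B$ a reduced divisor with $B+\mathrm{Exc}(\pi)+\pi_*^{-1}\Delta$ simple normal crossing. Let $v$ be monomial with respect to $B$, and an lc place of a complement $\Gamma$. Suppose that $\pi_*^{-1}\Gamma\geq H$ for an effective ample $\mathbf{Q}$-divisor $H$ containing no stratum of $B$. Then the graded ring of $v$ on the section ring of a Cartier multiple of $-K_X-\Delta$ is finitely generated, and its Proj is normal.
\end{itemize}

We first approximate $\beta$ by divisors. We write $A_\Delta(v)=A(v)-v(\Delta)$.

\begin{lem}\label{lem:approx}
For any $\epsilon>0$ there is a log Fano pair $(M,\Delta)$ such that $L=-K_M-\Delta$ is within $\epsilon$ of $\alpha$, and such that for all $v$ the ratios $A_\Delta(v)/A_\beta(v)$ and $S_L(v)/S(v)$ are within $\epsilon$ of $1$.
\end{lem}
\begin{proof}
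Choose a $\mathbf{Q}$-line bundle $T$ such that $c_1(T)-[\beta]$ is a small K\"ahler class. For large divisible $m$ the sheaf $\mathcal{O}(mT)\otimes\mathcal{J}(m\psi)$ is globally generated, by Nadel vanishing and Castelnuovo-Mumford regularity. Let $m\Delta$ be the divisor of a general section. On a log resolution $Y$ of $\mathcal{J}(m\psi)$, its pullback is the divisor of this ideal plus a smooth divisor $H$, and $0\leq v(H)\leq A_Y(v)\leq A(v)$. Together with \eqref{eq:dem} this gives
\[ |v(\Delta)-v(\beta)|\leq A(v)/m\leq CA_\beta(v)/m . \]
The statement about $S$ is Lemma~\ref{lem:S}(b).
\end{proof}

Consider the following property of a valuation $v$, which does not involve $\beta$.
\begin{itemize}
\item[(C)] For every effective divisor $D$ on $M$ there are $c>0$ and a complement $\Gamma\geq cD$ of $(M,0)$ that has $v$ as an lc place.
\end{itemize}

\begin{prop}\label{prop:compl}
If $\delta\leq1$ and $v$ attains the infimum in \eqref{eq:delta}, then $v$ satisfies \textup{(C)}.
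\end{prop}
\begin{proof}
We follow \cite[Lemma 3.1]{LXZ}, keeping track of the errors. Fix $D\neq0$. We first claim that there is a rational $c>0$ such that for every $\epsilon>0$ there is a log Fano pair $(M,\Theta)$ with
\begin{equation}\label{eq:Theta}
\Theta\geq cD,\qquad A_\Theta(v)<\epsilon .
\end{equation}
Given a small $\eta>0$, use Lemma~\ref{lem:approx} to choose $\Delta$ with $\delta(M,\Delta)>\delta-\eta$ and $A_\Delta(v)<(\delta+\eta)S_L(v)$. Let $D_m=\frac{1}{mN}\sum\mathrm{div}(s_i)$, where $s_1,\ldots,s_N$ is a basis of $H^0(mL)$ that is compatible both with $v$ and with the order of vanishing along $D$ (see \cite[Lemma 3.1]{AZ}). As $m\to\infty$ we have $v(D_m)\to S_L(v)$, and $D_m\geq c_mD$ with
\[ c_m\to\vol(L)^{-1}\int_0^\infty\vol(L-tD)\,dt . \]
This limit has a positive lower bound independent of $\eta$, since $L$ is close to $\alpha$.

Fix a rational $\delta'\in(\delta-2\eta,\delta-\eta)$ and let $\Theta=\Delta+\delta'D_m$. For large $m$ the pair $(M,\Theta)$ is klt, by the description of $\delta(M,\Delta)$ through basis type divisors \cite{BJ}. Moreover $-K_M-\Theta\sim_{\mathbf{Q}}(1-\delta')L$ is ample, and $A_\Theta(v)\leq4\eta S_L(v)$. This proves the claim.

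Let $\epsilon_0$ be given by (L2) for the coefficients of $cD$. Write $v=v_a$ with rationally independent weights. The function $b\mapsto A_\Theta(v_b)$ is convex and homogeneous, and it lies between $0$ and $A(v_b)$. So near $a$ it is Lipschitz, with a constant $C$ independent of $\Theta$.

By Kronecker's theorem, for any $\eta>0$ there are finitely many $b_i\in\mathbf{Z}_{>0}^r$ and reals $q_i\geq1$ such that $|b_i-q_ia|<\eta$, and such that $0$ is in the convex hull of the vectors $b_i-q_ia$. Then $a$ is a non-negative combination of the $b_i$, and
\[ A_\Theta(v_{b_i})\leq q_iA_\Theta(v)+C\eta . \]
Choose first $\eta$, then the $b_i$, and then $\Theta$ as in \eqref{eq:Theta}, so that the right hand side is less than $\epsilon_0$. Each $v_{b_i}$ is a positive integer multiple of the order of vanishing along a prime divisor $F_i$ over $M$. Hence $A_\Theta(F_i)<\epsilon_0$.

By \cite[Corollary 1.4.3]{BCHM} there is a $\mathbf{Q}$-factorial model $M'\to M$ whose exceptional divisors are exactly those $F_i$ that are exceptional over $M$. The crepant pullback $\Theta'$ of $\Theta$ is effective and klt, and $-K_{M'}-\Theta'$ is nef and big. So $M'$ is of Fano type and $(M',\Theta')$ has a complement.

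Let $F$ be the union of the $F_i$, and let $D'$ be the strict transform of $D$ with any components of $F$ removed. Then $\Theta'\geq cD'+(1-\epsilon_0)F$, so by (L2) the pair $(M',cD'+F)$ has a complement. Pushing forward, we obtain a complement $\Gamma\geq cD$ of $(M,0)$ for which all the $F_i$ are lc places. By convexity $A_\Gamma(v)\leq0$, so $v$ is an lc place too.
\end{proof}

\begin{prop}\label{prop:fg}
Suppose that $v=v_a$ satisfies \textup{(C)}, where the weights are rationally independent. Then for all $b$ in a neighborhood of $a$ the valuation $v_b$ is a special degeneration, and $S(v_b)$ is linear in $b$.
\end{prop}
\begin{proof}
Let $L=\sum L_i$, and choose $N>0$ and an effective divisor $D_0\sim NL+K_M$. Let $\Gamma_0\geq c_0D_0$ be given by (C). For small rational $\epsilon>0$ the divisor $\Delta=(1-\epsilon)\Gamma_0-\epsilon D_0$ is effective and klt, and $-K_M-\Delta\sim_{\mathbf{Q}}\kappa L$ with $\kappa=\epsilon N<1$.

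Choose $\pi:Y\to M$ and $B$ for $(M,\Delta)$ as in (L3), such that $v$ is monomial with respect to $B$. Let $H$ be a general very ample divisor on $Y$, and let $\Gamma_1\geq c_1\pi_*H$ be given by (C). Put $\Gamma=\epsilon(D_0+\Gamma_1)$. Since $\Delta+\Gamma=(1-\epsilon)\Gamma_0+\epsilon\Gamma_1$, the divisor $\Gamma$ is a complement of $(M,\Delta)$ with $v$ as an lc place. Also $\pi_*^{-1}\Gamma\geq\epsilon c_1H$.

To deal with all the $L_i$ at once, let $p:X\to M$ be the projective bundle $\mathrm{Proj}\,\mathrm{Sym}(\bigoplus L_i)$. The section ring of the ample line bundle $\mathcal{O}_X(1)$ is $R$. Let $\Sigma$ be the sum of the coordinate hyperplanes in $X$, so that $\Sigma\sim k\mathcal{O}_X(1)-p^*L$ and $K_X+\Sigma\sim p^*K_M$. Set
\[ \Delta_X=p^*\Delta+(1-\kappa)\Sigma,\qquad\Gamma_X=p^*\Gamma+\kappa\Sigma . \]
Then $(X,\Delta_X)$ is log Fano, $-K_X-\Delta_X\sim_{\mathbf{Q}}\kappa k\,\mathcal{O}_X(1)$, and $\Gamma_X$ is a complement.

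We use the resolution $Y\times_MX$, the pullback of $B$, and the monomial valuation $\tilde v$ with the same weights as $v$. This valuation is an lc place of $\Gamma_X$, and $\gr_{\tilde v}R=\gr_vR$. For small $\epsilon'>0$ the divisor $p^*H+\epsilon'\Sigma$ on the resolution is ample and contains no stratum of $p^*B$. So by (L3), a Veronese subring of $\gr_vR$ is finitely generated with normal Proj. As $\gr_vR$ is a domain, it is finitely generated as well.

The remaining argument is as in Li-Xu \cite{LX}. Expand sections as power series in $y_1,\ldots,y_r$, with coefficients in the function field of the center of $v$ on the model that defines $v_a$. Since the weights are independent, each section has a unique leading monomial. Choose homogeneous $s_1,\ldots,s_l\in R$ whose leading terms generate $\gr_vR$. For $b$ in a neighborhood $U$ of $a$, these sections have the same leading terms with respect to $v_b$.

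Each $H^0(\sum m_iL_i)$ has a basis of monomials in the $s_j$ whose leading terms are linearly independent over $\mathbf{C}$. This basis is compatible with $v_b$ for all $b\in U$, and the values of $v_b$ on it are linear in $b$. Therefore $\gr_{v_b}R\cong\gr_vR$, and $S_{\sum m_iL_i}(v_b)$ is linear on $U$ for every $m\neq0$. By Lemma~\ref{lem:S}(b), so is $S_\alpha(v_b)$.
\end{proof}

\begin{cor}\label{cor:unstable}
If $\delta<1$, then there is a rational special degeneration $v$ with $\Fut_\beta(v)<0$.
\end{cor}
\begin{proof}
Choose $\Delta$ by Lemma~\ref{lem:approx} with $\epsilon$ small, so that $\delta(M,\Delta)<1$ is close to $\delta$. By (L1) a divisorial valuation $v$ attains $\delta(M,\Delta)$, and for small $\epsilon$ we have $A_\beta(v)<S(v)$. Proposition~\ref{prop:compl}, applied to the current $[\Delta]$, shows that $v$ satisfies (C). So $v$ is a special degeneration by Proposition~\ref{prop:fg}.
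\end{proof}

\section{Proof of the main results}\label{sec:proof}
In this section $\alpha$ is big. We may assume that $e^{-V_\theta}\mu$ has finite mass. Indeed, this is clear if \eqref{eq:MA} has a solution, and it follows from Lemmas~\ref{lem:lct} and~\ref{lem:S}(a) if $\Fut_\beta\geq0$ on all valuations. By the openness theorem $c_1(M)$ then contains a klt K\"ahler current, so again $H^i(M,\mathcal{O})=0$ for $i>0$.

\subsection{The Ding functional}
Let $\mathcal{E}^1\subset\PSH(\theta)$ be the space of finite energy potentials, with the distance $d_1$ and the Monge-Amp\`ere energy $E$. We normalize $E$ so that $E(V_\theta)=0$ and $E(u+c)=E(u)+c$. We use the following facts from \cite{DDL}.

The energy is increasing, and upper semicontinuous in the $L^1$-topology. If $u\leq u'$, then $d_1(u,u')=E(u')-E(u)$. We have $E(u)\leq\sup u\leq C(1+d_1(V_\theta,u))$. Any two points are joined by a psh geodesic, which has constant $d_1$-speed, and along which $E$ is affine. If $u_j\to u$ in $L^1$ and $E(u_j)\to E(u)$, then $d_1(u_j,u)\to0$, as one sees by comparing both potentials with $(\sup_{i\geq j}u_i)^*$.

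The Ding functional is
\[ \mathcal{D}(u)=\mathcal{L}(u)-E(u),\qquad\mathcal{L}(u)=-\log\int_Me^{-u}\,d\mu . \]
The functional $\mathcal{L}$ is finite on $\mathcal{E}^1$ by \cite[Proposition 2.5]{DZ}, and it is continuous there in the $L^1$-topology by the theorem of Demailly-Koll\'ar \cite{DK}. Since $\beta\geq0$, it is convex along subgeodesics \cite{BP,Bern}. Up to additive constants, the solutions of \eqref{eq:MA} are exactly the minimizers of $\mathcal{D}$ on $\mathcal{E}^1$, see \cite[Section 5]{DZ}.

For a valuation $v$ the potentials $\phi^v_\tau$ form a bounded maximal test curve, since by \eqref{eq:kis} the condition $v(\phi)\geq\tau$ is preserved under regularized suprema. By the correspondence of Ross-Witt Nystr\"om \cite{RWN}, in the form given in \cite[Section 3]{DZ}, the Legendre transform
\[ u^v_t=\sup_\tau\,(\phi^v_\tau+t\tau) \]
is a geodesic ray starting at $V_\theta$, with minimal singularities, and
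\begin{equation}\label{eq:energy}
E(u^v_t)=tS(v).
\end{equation}
From the definition and \eqref{eq:kis}, for all non-positive $\phi\in\PSH(\theta)$ we have
\begin{equation}\label{eq:uv}
\phi+tv(\phi)\leq u^v_t\ \text{ on }M,\qquad u^v_t\leq C\ \text{ on }P_t .
\end{equation}
The $\Omega$-volume of $P_t$ is comparable to $e^{-tA(v)}$, and $\psi\leq C-tv(\beta)$ on $P_t$. Therefore
\begin{equation}\label{eq:Lbound}
u\leq C\ \text{ on }P_t\quad\Longrightarrow\quad\mathcal{L}(u)\leq tA_\beta(v)+C' .
\end{equation}
In particular $\mathcal{D}(u^v_t)\leq t\,\Fut_\beta(v)+C$.

The next lemma goes in the opposite direction. It refines the relation between rays and the threshold $\delta$ in \cite[Theorem 1.5]{DZ}, by producing a single valuation that controls the whole ray.

\begin{lem}\label{lem:ray}
Let $u_t$, $t>0$, be a subgeodesic ray in $\mathcal{E}^1$. Suppose that $u_t\leq Ct$ and $\mathcal{L}(u_t)\leq C$ for all $t$, and that $\sup u_t\geq ct$ for large $t$, where $c>0$. Then there is a valuation $v$ such that for all $t$
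\[ u_t\leq u^v_t-tA_\beta(v),\quad\text{and hence}\quad E(u_t)\leq-t\,\Fut_\beta(v). \]
\end{lem}
\begin{proof}
Let $\hat u_\tau=\inf_{t>0}(u_t-t\tau)$. By Kiselman's minimum principle this is $\theta$-psh or identically $-\infty$. It is non-positive, concave and decreasing in $\tau$, and $u_t=\sup_\tau(\hat u_\tau+t\tau)$. It is $-\infty$ for $\tau>C$. If $\hat u_\tau\equiv-\infty$, then $u_t\leq t\tau$ for all $t$, and so $\tau\geq c$.

For $0<\tau<c$ we have $\int e^{-\hat u_\tau}d\mu=\infty$, since otherwise $\mathcal{L}(u_t)\geq t\tau+\mathcal{L}(\hat u_\tau)$ would be unbounded. So $\lambda(\psi+\hat u_\tau)\geq1$ for these $\tau$. This function of $\tau$ is finite and convex on $(-\infty,c)$, hence continuous, and the inequality also holds at $\tau=0$. By Lemma~\ref{lem:lct} there is a valuation $v$ with $v(\hat u_0)\geq A_\beta(v)$.

The function $\tau\mapsto v(\hat u_\tau)$ is convex and non-decreasing. A supporting line at $0$ gives $\kappa\geq0$ such that
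\[ v(\hat u_\tau)\geq A_\beta(v)+\kappa\tau\quad\text{whenever }\hat u_\tau\not\equiv-\infty . \]
If $\kappa=0$, then $u_t\leq\phi^v_{A_\beta(v)}+Ct$, so $v(u_t+\psi)\geq A(v)$. By Lemma~\ref{lem:lct} this contradicts the finiteness of $\mathcal{L}(u_t)$. So $\kappa>0$, and after rescaling $v$ we can take $\kappa=1$. Then $\hat u_\tau\leq\phi^v_{\tau+A_\beta(v)}$ for all $\tau$. The result follows by taking Legendre transforms and using \eqref{eq:energy}.
\end{proof}

\subsection{Vector fields}
Let $\xi$, $\sigma_z$ and the fixed point $p$ be as in the definition of $v_\xi$. The form $\theta$ is a real combination of curvature forms of Hermitian line bundles. We lift the torus action to each of these, acting trivially on the fiber over $p$. Pulling back metrics then gives an action on $\PSH(\theta)$,
\[ \sigma_z^\#\phi=\phi\circ\sigma_z+h_z,\qquad dd^ch_z=\sigma_z^*\theta-\theta . \]
Here $|h_t|\leq C|t|$ for real $t$, and $h_z$ is uniformly bounded for imaginary $z$. Using invariant frames near $p$, we also see that $h_t$ is uniformly bounded on $P_0$ for $t\geq0$. We set $w_t=\sigma_{-t}^\#V_\theta$.

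\begin{lem}\label{lem:flow}
For $t\geq0$ and non-positive $\phi\in\PSH(\theta)$ we have
\begin{equation}\label{eq:flow}
\sup_M\sigma_t^\#\phi\leq C-tv_\xi(\phi),
\end{equation}
and
\begin{equation}\label{eq:w}
\phi+tv_\xi(\phi)\leq w_t+C\ \text{ on }M,\qquad w_t\leq C\ \text{ on }P_t .
\end{equation}
If $\sigma_z^*\beta=\beta$ for all $z$, and $\Fut_\beta\geq0$ on all valuations, then $\mathcal{D}(\sigma_t^\#u)=\mathcal{D}(u)$ for all $u\in\mathcal{E}^1$ and $t\in\mathbf{R}$.
\end{lem}
\begin{proof}
On $P_0$ the bound \eqref{eq:flow} follows from \eqref{eq:kis}, since $\sigma_t(P_0)=P_t$. It extends to $M$ because $\sup_M\leq\sup_{P_0}+C$ for all $\theta$-psh functions, by compactness. Hence $\sigma_t^\#\phi\leq V_\theta+C-tv_\xi(\phi)$, and applying $\sigma_{-t}^\#$ gives the first part of \eqref{eq:w}. For the second part, note that $w_t\circ\sigma_t=V_\theta-h_t$.

If $\sigma_t^*\beta=\beta$, then $\sigma_t^*\mu$ is a constant multiple of $e^{-h_t}\mu$. Together with the cocycle property of $E$, this shows that there are constants $l,e$ such that for all $u$ and $t$
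\[ \mathcal{L}(\sigma_{-t}^\#u)=\mathcal{L}(u)+lt,\qquad E(\sigma_{-t}^\#u)=E(u)+et . \]
Let $\phi_0\leq0$ be a potential with minimal singularities that is invariant under the compact torus. Such a potential is obtained by averaging $V_\theta$. If $e>l$, then Lemma~\ref{lem:ray} applies to the subgeodesic ray $\sigma_{-t}^\#\phi_0-lt$, and it gives a valuation with $\Fut_\beta(v)\leq l-e<0$. If $e<l$, we argue in the same way with $\sigma_t^\#\phi_0+lt$. So $e=l$.
\end{proof}

\subsection{Existence}
The following is the main analytic result. Taking $v'=v$ shows in particular that $v$ is not a product valuation.

\begin{prop}\label{prop:exist}
Suppose that $\Fut_\beta\geq0$ on all valuations, and that \eqref{eq:MA} has no solution. Then there is a valuation $v$ with $\Fut_\beta(v)=0$, such that every product valuation $v'\geq v$ satisfies $A_\beta(v')\geq A_\beta(v)+\frac12$.
\end{prop}
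\begin{proof}
Let $G$ be the group generated by the real flows $\sigma_t$ of all the vector fields that define product valuations. It acts on $\{E=0\}\subset\mathcal{E}^1$, by pulling back currents and normalizing their potentials. This action is by $d_1$-isometries, and it preserves $\mathcal{D}$ by Lemma~\ref{lem:flow}.

Take a minimizing sequence $u_j$ for $\mathcal{D}$, with $E(u_j)=0$ and $\mathcal{D}(u_j)\leq\mathcal{D}(V_\theta)$. After moving each $u_j$ in its orbit, we can assume that
\begin{equation}\label{eq:closest}
t_j:=d_1(V_\theta,u_j)\leq d_1(g\cdot V_\theta,u_j)+1\quad\text{for all }g\in G .
\end{equation}
If a subsequence of the $t_j$ were bounded, then an $L^1$-limit of the $u_j$ would minimize $\mathcal{D}$ and give a solution. So $t_j\to\infty$.

Let $u^j_t$, $0\leq t\leq t_j$, be the geodesic from $V_\theta$ to $u_j$. Then $E(u^j_t)=0$. By convexity $\mathcal{L}(u^j_t)\leq\mathcal{L}(V_\theta)$ and $u^j_t\leq Ct$. With $s=\sup u^j_t$ we have
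\[ t\leq d_1(V_\theta,V_\theta+s)+d_1(V_\theta+s,u^j_t)=2s . \]
Regarded as quasi-psh functions on $M$ times a strip, a subsequence of the $u^j$ therefore converges in $L^1_{loc}$ to a subgeodesic ray $u_t$. For each $t>0$ we have $\limsup u^j_t\leq u_t$, and the convex functions $\int u^j_t\,\Omega$ converge to $\int u_t\,\Omega$. So $u^j_t\to u_t$ in $L^1$. It follows that
\[ E(u_t)\geq0,\qquad\mathcal{L}(u_t)\leq\mathcal{L}(V_\theta),\qquad t/2\leq\sup u_t\leq Ct . \]

Let $v$ be given by Lemma~\ref{lem:ray}. Then $0\leq E(u_t)\leq-t\,\Fut_\beta(v)\leq0$. Hence $\Fut_\beta(v)=0$ and $E(u_t)=0$, and so $d_1(u^j_t,u_t)\to0$ for each $t$.

Now let $v'=v_\xi\geq v$ be a product valuation. Let $\bar w_t=w_t-E(w_t)$, which lies in the $G$-orbit of $V_\theta$. By \eqref{eq:w} we have $u^v_t\leq u^{v'}_t\leq w_t+C$. Therefore
\[ u_t\leq\bar w_t+e_t,\qquad\text{where } e_t=E(w_t)+C-tA_\beta(v). \]
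Both $u_t$ and $\bar w_t$ have zero energy, so $e_t\geq0$ and $d_1(u_t,\bar w_t)\leq2e_t$. The invariance of $\mathcal{D}$, together with \eqref{eq:Lbound} and \eqref{eq:w}, gives
\[ E(w_t)=\mathcal{L}(w_t)-\mathcal{D}(V_\theta)\leq tA_\beta(v')+C . \]
Finally, by \eqref{eq:closest},
\[ t_j-1\leq d_1(\bar w_t,u_j)\leq2e_t+d_1(u_t,u^j_t)+t_j-t . \]
Letting $j\to\infty$, we obtain
\[ t-1\leq2e_t\leq2t\,\big(A_\beta(v')-A_\beta(v)\big)+C, \]
and the result follows as $t\to\infty$.
\end{proof}

\subsection{The converse}
We use the following Bando-Mabuchi theorem of Li-Sun-Wang-Zhou \cite{LSWZ}, which extends that of Berndtsson \cite{Bern}. Let $u_t$, $0\leq t\leq s$, be the geodesic joining two solutions of \eqref{eq:MA}. Then there is a holomorphic vector field whose complex flow satisfies
\begin{equation}\label{eq:BM}
\sigma_z^*\beta=\beta,\qquad\sigma_t^*\theta_{u_t}=\theta_{u_0},\qquad\sigma_{\sqrt{-1}y}^*\theta_{u_0}=\theta_{u_0},
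\end{equation}
for all $z\in\mathbf{C}$, $t\in[0,s]$ and $y\in\mathbf{R}$. The strategy of the next proof is that of Berman \cite{Berman}.

\begin{prop}\label{prop:converse}
If \eqref{eq:MA} has a solution $u$, then $\Fut_\beta(v)\geq0$ for all valuations $v$, and equality implies that $v$ is a product valuation.
\end{prop}
\begin{proof}
Choose $C$ with $|u-V_\theta|\leq C$. By the comparison principle, the geodesics on $[0,s]$ joining $u$ to $u^v_s-C$ increase with $s$, and they stay within $C$ of $u^v_t$. Their limit is a geodesic ray $u_t$ starting at $u$, with $|u_t-u^v_t|\leq C$. The convex function $\mathcal{D}(u_t)$ is smallest at $t=0$, and it is at most $t\,\Fut_\beta(v)+C'$. So $\Fut_\beta(v)\geq0$.

Suppose that equality holds. Then $\mathcal{D}(u_t)$ is constant, so each $\theta_{u_t}$ is a solution. For each $s$ we obtain a vector field $\xi_s$ satisfying \eqref{eq:BM} on $[0,s]$.

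The stabilizer $K\subset\mathrm{Aut}^0(M)$ of $\theta_u$ is compact. Indeed, it preserves the measure $\nu=e^{-u}\mu$, which has an $L^q$-density for some $q>1$ and defines a singular metric on $-K_M$. So it preserves the function $f\mapsto\int\log|f|^2_\nu\,d\nu$ on the non-zero elements of $H^0(-mK_M)$. This function differs from $\nu(M)\log\|f\|^2$ by a bounded amount, for any norm. Hence the closed subgroup $K$ is bounded in a faithful representation.

By \eqref{eq:BM}, both $\xi_s-\xi_{s'}$ and $J(\xi_s-\xi_{s'})$ lie in the Lie algebra of $K$. By Liouville's theorem $\xi_s=\xi_{s'}$. So there is a single field $\xi$, and the flow of $J\xi$ lies in a compact torus. For the moment we allow $\xi=0$, with $v_\xi=0$ and $P_t=P_0$. Since $E(u_t)$ is affine, we have $u_t=\sigma_{-t}^\#u+ct$ for a constant $c$. Thus
\[ u^v_t=w_t+ct+O(1), \]
uniformly on $M$ and in $t$.

Let $\phi\in\PSH(\theta)$ be non-positive. By \eqref{eq:uv} and \eqref{eq:w} we have $\phi+tv(\phi)\leq ct+C$ on the polydiscs of $v_\xi$, so $v_\xi(\phi)\geq v(\phi)-c$. In the same way $\phi+tv_\xi(\phi)\leq-ct+C$ on the polydiscs of $v$, so $v(\phi)\geq v_\xi(\phi)+c$. Hence $v=v_\xi+c$ on $\PSH(\theta)$. Apply this to $\phi$ and to $\phi+\epsilon\log|f|^2$, where $\theta_\phi$ is a K\"ahler current and $f$ is any section of an ample line bundle. We get $v(f)=v_\xi(f)$. So $v=v_\xi$, and in particular $\xi\neq0$.
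\end{proof}

\subsection{Completion of the proofs}
Theorem~\ref{thm:big} follows at once from Propositions~\ref{prop:exist} and~\ref{prop:converse}.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:rational}\textup{(a)}]
If a solution exists, then $(M,\beta)$ is K-polystable by Proposition~\ref{prop:converse}.

Conversely, suppose that the condition of K-polystability holds for all rational special degenerations, and that there is no solution. By Corollary~\ref{cor:unstable} we have $\Fut_\beta\geq0$ on all valuations. Let $v$ be given by Proposition~\ref{prop:exist}. Then $\delta=1$, and $v$ attains this infimum. By Propositions~\ref{prop:compl} and~\ref{prop:fg}, $v$ is a special degeneration. It has $\Fut_\beta(v)=0$ and it is not a product valuation, so $(M,\beta)$ is not K-polystable. This proves Theorem~\ref{thm:main}.

Now assume in addition that $\beta$ has zero Lelong numbers or analytic singularities. Then there are finitely many ideals $\mathfrak{b}_i$ and reals $c_i\geq0$ such that $v'(\beta)=\sum c_iv'(\mathfrak{b}_i)$ for all valuations $v'$. In the first case the sum is empty, by Skoda's theorem and \eqref{eq:dem}.

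Write $v=v_a$ with rationally independent weights. Each function $b\mapsto v_b(\mathfrak{b}_i)$ is rational piecewise linear, so it is linear near $a$. By Proposition~\ref{prop:fg}, $\Fut_\beta(v_b)$ is then linear near $a$. It is non-negative and vanishes at $a$, so it vanishes near $a$. Choose a rational vector $b$ close to $a$, with $b_i\geq a_i$ for all $i$. Then $v_b$ is a rational special degeneration with zero Futaki invariant, so it is a product valuation. But $v_b\geq v$ and $A_\beta(v_b)<A_\beta(v)+\frac12$, which contradicts Proposition~\ref{prop:exist}. So a solution exists, and $(M,\beta)$ is K-polystable.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lelong}]
Suppose that $(M,\beta)$ admits a solution, and that $\beta'$ has the same class and the same Lelong numbers along divisors over $M$. By continuity $v(\beta')=v(\beta)$ for all $v$, so $\Fut_{\beta'}=\Fut_\beta$. By Theorem~\ref{thm:big} it is enough to show that a complex flow $\sigma_z$ as above that preserves $\beta$ also preserves $\beta'$.

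Write $\beta=\eta+dd^c\chi$ and $\beta'=\eta+dd^c\chi'$ with $\eta$ smooth, and define $\sigma_z^\#$ using $\eta$. The difference $\sigma_z^\#\chi-\chi$ is a constant, which is additive in $z$ and bounded for imaginary $z$. Taking suprema over $P_0$, we find that
\begin{equation}\label{eq:inv}
\sigma_z^\#\chi=\chi-v_\xi(\beta)\,\mathrm{Re}\,z .
\end{equation}
The estimate \eqref{eq:flow} holds with $\eta$ in place of $\theta$. It gives $\sup\sigma_z^\#\chi'\leq\sup\sigma_z^\#\chi+C$ for $\mathrm{Re}\,z\geq0$. This inequality does not depend on the lift of the action, so using $-\xi$ we obtain it for all $z$. For each $x$ the function $z\mapsto(\sigma_z^\#\chi')(x)+v_\xi(\beta)\,\mathrm{Re}\,z$ is therefore subharmonic and bounded above on $\mathbf{C}$. So it is constant, and $\sigma_z^*\beta'=\beta'$.
\end{proof}

\section{An example}\label{sec:example}
We now prove Theorem~\ref{thm:rational}(b). For $\ell\in\mathbf{R}^3$ let $\bar\ell$ be its orthogonal projection to the plane $\{\ell_0+\ell_1+\ell_2=0\}$. Fix a unit vector $e$ in this plane that is not proportional to a rational vector, and let
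\[ \Psi(\ell)=\frac{\ell_0+\ell_1+\ell_2}{3}+\frac1{10}\Big(\langle e,\bar\ell\rangle+\sqrt{1+|\bar\ell|^2}\Big). \]
This function is convex and increasing in each variable, and $\Psi(\ell+(c,c,c))=\Psi(\ell)+c$. Substituting $\ell_i=\log|x_i|^2$, we obtain a psh metric on $\mathcal{O}(1)$ over $\mathbf{P}^2$. Let $\beta$ be its curvature, so that $\alpha=c_1(\mathcal{O}(2))$.

The current $\beta$ is klt, since $e^{-\Psi}\leq|x_0x_1x_2|^{-2/3}$. It is a K\"ahler form on $(\mathbf{C}^*)^2$. By \eqref{eq:inv}, a current preserved by a complex flow vanishes along the orbits. So there are no product valuations.

For a valuation $v$ let $a_i=v(x_i)$, so that $\min a_i=0$. For each unit vector $q$ in the plane we have $\Psi\geq\sum_i\big(\frac13+\frac1{10}(e_i+q_i)\big)\ell_i$. Optimizing over $q$ gives
\[ v(\beta)\leq\frac13\sum a_i-\frac1{10}\big(|\bar a|-\langle e,\bar a\rangle\big). \]
Since $\mathbf{P}^2$ is K\"ahler-Einstein, we also have $S(v)=\frac23S_{-K}(v)\leq\frac23A(v)$. Therefore
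\begin{equation}\label{eq:ex}
\Fut_\beta(v)\geq\frac13\Big(A(v)-\sum a_i\Big)+\frac1{10}\big(|\bar a|-\langle e,\bar a\rangle\big).
\end{equation}

The first term is non-negative, because the coordinate triangle is log canonical, and it vanishes only if $v$ is monomial in the $x_i$. The second term is non-negative, and it vanishes only if $\bar a\in\mathbf{R}_{\geq0}\,e$. So $\Fut_\beta(v)>0$, unless $v$ is a multiple of the monomial valuation $v_*$ with $\bar a=e$. As $v_*$ is not divisorial, every rational special degeneration has positive Futaki invariant.

For $v_*$ itself, $A(v_*)=\sum a_i$, and the monomial basis gives $S(v_*)=\frac23\sum a_i$. The supremum of $\Psi$ over $P_t$ is $\Psi(-ta)+O(1)$, so $v_*(\beta)=\frac13\sum a_i$. Hence $\Fut_\beta(v_*)=0$. By Theorem~\ref{thm:big} there is no twisted K\"ahler-Einstein metric.

Finally, consider a non-trivial normal ample test configuration for $(\mathbf{P}^2,\mathcal{O}(2))$. Take $\theta$ to be K\"ahler, and let $u_t$ be the associated geodesic ray starting at $0$, shifted by a linear function of $t$ so that $E(u_t)=0$. Then $\sup u_t=ct$ with $c>0$, and the twisted Ding invariant is the slope at infinity of the convex function $\mathcal{L}(u_t)$, see \cite{BBJ,BHJ}.

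Suppose that this slope is not positive. Lemma~\ref{lem:ray} gives a valuation $v$ with $u_t\leq u^v_t-tA_\beta(v)$ and $\Fut_\beta(v)\leq0$. Then $v$ is a multiple of $v_*$, and $\Fut_\beta(v)=0$. The two rays have the same energy, so they are equal. For a section $s$ of $\mathcal{O}(2)$ let
\[ \tau(s)=\sup\{\tau\,:\,\log|s|^2+t\tau\leq u_t+O(1)\}. \]
By \eqref{eq:uv} we have $\tau(s)=v(s)-A_\beta(v)$.

On the other hand, put $t=-\log|z|^2$. Up to the shift, the ray of a test configuration has the singularities of a rational power of an ideal on $\mathbf{P}^2\times\mathbf{C}$ that is cosupported on $\{z=0\}$. Computing $\tau(s)$ on a log resolution of this ideal shows that all the differences $\tau(s)-\tau(s')$ are rational. Taking the sections $x_i^2$, we find that $e$ is proportional to a rational vector, which is a contradiction. So the Ding invariant is positive. \qed

\begin{thebibliography}{99}
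\bibitem{AZ} H. Abban and Z. Zhuang, \emph{K-stability of Fano varieties via admissible flags}, Forum Math. Pi \textbf{10} (2022).
\bibitem{Berman} R. Berman, \emph{K-polystability of $\mathbf{Q}$-Fano varieties admitting K\"ahler-Einstein metrics}, Invent. Math. \textbf{203} (2016).
\bibitem{BBEGZ} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj and A. Zeriahi, \emph{K\"ahler-Einstein metrics and the K\"ahler-Ricci flow on log Fano varieties}, J. Reine Angew. Math. \textbf{751} (2019).
\bibitem{BBJ} R. Berman, S. Boucksom and M. Jonsson, \emph{A variational approach to the Yau-Tian-Donaldson conjecture}, J. Amer. Math. Soc. \textbf{34} (2021).
\bibitem{Bern} B. Berndtsson, \emph{A Brunn-Minkowski type inequality for Fano manifolds and some uniqueness theorems in K\"ahler geometry}, Invent. Math. \textbf{200} (2015).
\bibitem{BP} B. Berndtsson and M. P\u{a}un, \emph{Bergman kernels and the pseudoeffectivity of relative canonical bundles}, Duke Math. J. \textbf{145} (2008).
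\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).
\bibitem{BJ} H. Blum and M. Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. \textbf{365} (2020).
\bibitem{BLZ} H. Blum, Y. Liu and C. Zhou, \emph{Optimal destabilization of K-unstable Fano varieties via stability thresholds}, Geom. Topol. \textbf{26} (2022).
\bibitem{BFJ} S. Boucksom, C. Favre and M. Jonsson, \emph{Valuations and plurisubharmonic singularities}, Publ. Res. Inst. Math. Sci. \textbf{44} (2008).
\bibitem{BHJ} S. Boucksom, T. Hisamoto and M. Jonsson, \emph{Uniform K-stability, Duistermaat-Heckman measures and singularities of pairs}, Ann. Inst. Fourier \textbf{67} (2017).
\bibitem{CDS} X. Chen, S. Donaldson and S. Sun, \emph{K\"ahler-Einstein metrics on Fano manifolds I--III}, J. Amer. Math. Soc. \textbf{28} (2015).
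\bibitem{DDL} T. Darvas, E. Di Nezza and C. H. Lu, \emph{$L^1$ metric geometry of big cohomology classes}, Ann. Inst. Fourier \textbf{68} (2018).
\bibitem{DR} T. Darvas and Y. Rubinstein, \emph{Tian's properness conjectures and Finsler geometry of the space of K\"ahler metrics}, J. Amer. Math. Soc. \textbf{30} (2017).
\bibitem{DX} T. Darvas and M. Xia, \emph{The closures of test configurations and algebraic singularity types}, Adv. Math. \textbf{397} (2022).
\bibitem{DZ} T. Darvas and K. Zhang, \emph{Twisted K\"ahler-Einstein metrics in big classes}, Comm. Pure Appl. Math. \textbf{77} (2024).
\bibitem{DZ2} T. Darvas and K. Zhang, \emph{Demailly-Koll\'ar continuity on klt pairs, and applications to alpha and delta invariants}, arXiv:2608.23505.
\bibitem{DK} J.-P. Demailly and J. Koll\'ar, \emph{Semi-continuity of complex singularity exponents and K\"ahler-Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ecole Norm. Sup. \textbf{34} (2001).
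\bibitem{Fuj} K. Fujita, \emph{A valuative criterion for uniform K-stability of $\mathbf{Q}$-Fano varieties}, J. Reine Angew. Math. \textbf{751} (2019).
\bibitem{HL} J. Han and C. Li, \emph{On the Yau-Tian-Donaldson conjecture for generalized K\"ahler-Ricci soliton equations}, arXiv:2006.00903.
\bibitem{Hat} M. Hattori, \emph{On K-stability of Calabi-Yau fibrations}, arXiv:2203.11460.
\bibitem{JM} M. Jonsson and M. Musta\c{t}\u{a}, \emph{Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier \textbf{62} (2012).
\bibitem{JM2} M. Jonsson and M. Musta\c{t}\u{a}, \emph{An algebraic approach to the openness conjecture of Demailly and Koll\'ar}, J. Inst. Math. Jussieu \textbf{13} (2014).
\bibitem{LM} R. Lazarsfeld and M. Musta\c{t}\u{a}, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009).
\bibitem{Li} C. Li, \emph{$G$-uniform stability and K\"ahler-Einstein metrics on Fano varieties}, Invent. Math. \textbf{227} (2022).
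\bibitem{LX} C. Li and C. Xu, \emph{Stability of valuations: higher rational rank}, Peking Math. J. \textbf{1} (2018).
\bibitem{LSWZ} Y. Li, H. Sun, Z. Wang and X. Zhou, \emph{A solution to Berndtsson's problem and uniqueness of twisted KE currents}, arXiv:2609.18141.
\bibitem{LXZ} Y. Liu, C. Xu and Z. Zhuang, \emph{Finite generation for valuations computing stability thresholds and applications to K-stability}, Ann. of Math. \textbf{196} (2022).
\bibitem{RS} J. Ross and G. Sz\'ekelyhidi, \emph{Twisted K\"ahler-Einstein metrics}, arXiv:1911.03442.
\bibitem{RWN} J. Ross and D. Witt Nystr\"om, \emph{Analytic test configurations and geodesic rays}, J. Symplectic Geom. \textbf{12} (2014).
\bibitem{TZ} G. Tian and K. Zhang, \emph{On the geometry of K-semistable manifolds}, arXiv:2612.01921.
\bibitem{WN} D. Witt Nystr\"om, \emph{Monotonicity of non-pluripolar Monge-Amp\`ere masses}, Indiana Univ. Math. J. \textbf{68} (2019).
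\bibitem{Xu} C. Xu, \emph{A minimizing valuation is quasi-monomial}, Ann. of Math. \textbf{191} (2020).
\bibitem{Zh} K. Zhang, \emph{A quantization proof of the uniform Yau-Tian-Donaldson conjecture}, arXiv:2102.02438.
\end{thebibliography}

\end{document}
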